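\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\tr{\operatorname{tr}}
\def\TV{\operatorname{TV}}

\begin{document}

\title{\bf Sharp Gaussian Approximation of Statistical Experiments without Linear Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A large sample from a regular model carries nearly the same information as a Gaussian shift. Proofs of this fact rely on a parameter set of bounded dimension or on a linear approximation scheme such as histograms or wavelets. We determine how large the parameter set may be when neither is available. For $n$ observations from any of $N$ distributions with small local likelihood ratios, we show that the Le Cam distance to Gaussian white noise is at most of order $(N/n)^{1/2-\epsilon}$, for every $\epsilon>0$. For $N\le n$, we construct families whose distance from every Gaussian shift is at least of order $(N/n)^{1/2}$. Gaussian approximation therefore holds uniformly if and only if $N=o(n)$. For general parameter sets, the critical Hellinger metric dimension for the white noise approximation is $2\log n/\log\log n$, including the constant $2$. The proof embeds the observations in Wright--Fisher diffusions and uses the posterior from one half of the sample to couple the other half.
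\end{abstract}

\section{Introduction}

Approximation by Gaussian shifts is a basic tool of asymptotic statistics. When two experiments are close in the distance of \citet{lecam1964}, every procedure in one has a counterpart in the other with nearly the same risk, simultaneously for all bounded losses. Questions about an i.i.d.\ sample can then be answered in a white noise model.

Two kinds of conditions are known to justify this step. The first limits the size of the model: \citet{lecam1985} obtains global Gaussian approximations for families of finite Hellinger metric dimension. The second exploits linear structure: \citet{nussbaum1996} treats infinite-dimensional H\"older classes, whose members are well approximated by histograms. Conditions of the first kind are attractive because they involve only distances between distributions, as do the conditions that govern rates of estimation \citep{lecam1973}. They leave open how quickly the model may grow with the sample size. To our knowledge, the answer has not been determined even for a finite list of hypotheses.

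We answer this question for models whose local log-likelihood ratios are of order $n^{-1/2}$, up to a factor $\kappa$. Our first result bounds the Le Cam distance to white noise by a multiple of $(\kappa^2\Lambda/n)^{1/2-\epsilon}$. Here $\Lambda$ counts the hypotheses that can be confused with a given one, and it never exceeds their total number $N$. The sample space and the geometry of the family are arbitrary.

Our second result shows that this bound cannot be improved, apart from $\epsilon$. There are families of $N$ distributions whose distance from every Gaussian shift is at least a multiple of $\min\{1,\kappa\sqrt{N/n}\}$. For fixed $\kappa$, the exact condition for uniform Gaussian approximation is thus $N=o(n)$, with no logarithmic factor.

Our third result concerns metric dimension. White noise approximation holds whenever the dimension stays below $(2-\epsilon)\log n/\log\log n$, and it can fail at dimension $(2+\epsilon)\log n/\log\log n$. By comparison, multinomial models may have almost $\sqrt n$ parameters \citep{carter2002}. Metric information alone therefore supports a much smaller range of Gaussian approximations than linear structure does.

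\textit{Related literature.}
The general theory is developed in \citet{lecam1986} and \citet{torgersen1991}. Quantitative approximations in fixed dimension include \citet{muller1979} and \citet{mammen1987}. Nonparametric equivalence results include \citet{brownlow1996}, \citet{nussbaum1996}, \citet{brown2004}, \citet{reiss2008} and \citet{ray2018}, and \citet{brownzhang1998} prove nonequivalence at smoothness $1/2$. These nonparametric results all concern smoothness classes.

The closest precedent for our coupling is the high-dimensional central limit theorem of \citet{emz2020}, which sharpens \citet{zhai2018}. We take from it the idea of embedding every summand in a continuous martingale and comparing the total quadratic variation with its mean. The embedding we use is a form of stochastic localization \citep{eldan2013}. A Wasserstein bound under one reference law does not by itself control the Le Cam distance, and a coupling centered at one pilot estimate loses a factor $\log N$ in the threshold. We address the first point by coupling the likelihood processes under all parameter values, and the second by chaining in the manner of \citet{talagrand2014}. Localizing each half of a sample by means of the other half is a classical device; see \citet{nussbaum1996}.

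\textit{Organization.}
Section \ref{sec:setup} defines the experiments and describes the construction. Section \ref{sec:high} gives the upper bounds. Section \ref{sec:prim} derives the two thresholds. Appendix \ref{app:proofs} contains the proofs, and Appendix \ref{app:lemmas} three auxiliary lemmas.

\textit{Notation.}
We write $\TV(P,Q)=\sup_A|P(A)-Q(A)|$ and $\mu g=\int g\,d\mu$. The relation $a\lesssim b$ means $a\le Cb$, where $C$ depends at most on the exponent $\epsilon$. For symmetric operators, $\preceq$ is the positive semidefinite order, and $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm. The standard normal distribution function is $\Phi$.

\section{Setup and Construction}\label{sec:setup}

\subsection{The Model Setup}

Let $\{P_\theta:\theta\in\Theta\}$ be distributions on a standard Borel space, with densities $p_\theta$ relative to a $\sigma$-finite measure $\nu$. The family may depend on $n$. The experiment $\cE_m$ consists of $m$ independent observations from $P_\theta$. In the white noise experiment $\cG_m$, one observes an isonormal Gaussian process on $L^2(\nu)$ shifted by $2\sqrt{m\,p_\theta}$. More generally, a \emph{Gaussian shift} is an isonormal process on a Hilbert space, shifted by a vector that depends on $\theta$. We measure distances on the scale of the full sample:
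\[
d(\theta,\theta')=2\sqrt n\,\big\|\sqrt{p_\theta}-\sqrt{p_{\theta'}}\big\|_{L^2(\nu)}.
\]
In both $\cE_m$ and $\cG_m$, the Hellinger affinity between the laws at $\theta$ and $\theta'$ is at most
\begin{equation}\label{eq:aff}
\exp\{-m\,d(\theta,\theta')^2/(8n)\}.
\end{equation}

The deficiency of $\cE=(E_\theta)$ relative to $\cF=(F_\theta)$ is $\inf_K\sup_\theta\TV(KE_\theta,F_\theta)$, where $K$ ranges over Markov kernels. The Le Cam distance $\Delta(\cE,\cF)$ is the larger of the two deficiencies.

Suppose $\Theta$ is finite. For weights $\pi_\theta\ge0$ and a utility $u(\theta,a)$, let $V_\pi(\cE,u)$ be the largest $\pi$-weighted expected utility that a decision rule attains in $\cE$. Define
\[
\Delta_\pi(\cE,\cF)=\sup_u|V_\pi(\cE,u)-V_\pi(\cF,u)|,
\]
where the supremum is over finite action sets and utilities with values in $[0,1]$. Le Cam's randomization criterion (\citealp[Chapter 2]{lecam1986}; \citealp[Chapter 6]{torgersen1991}) states that
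\begin{equation}\label{eq:rand}
\Delta(\cE,\cF)=\sup_\pi\Delta_\pi(\cE,\cF),
\end{equation}
the supremum being over priors. We also use its elementary half for general action sets: if a utility takes values in an interval of length $b$, the two Bayes values differ by at most $b\,\Delta(\cE,\cF)$.

Two further inequalities follow from the definitions. For $S\subset\Theta$,
\begin{equation}\label{eq:restrict}
\Delta_\pi(\cE,\cF)\le\Delta_{\pi1_S}(\cE,\cF)+\pi(\Theta\setminus S).
\end{equation}
If the experiments have the same sample space, then
\begin{equation}\label{eq:same}
\Delta_\pi(\cE,\cF)\le\sum_\theta\pi_\theta\TV(E_\theta,F_\theta).
\end{equation}

\subsection{Motivation of the Coupling}\label{sec:wf}

To apply \eqref{eq:same}, we place the sample and a Gaussian shift on one probability space. Suppose the sample space has $K$ points, and let $\mu_0$ be a reference distribution. The Wright--Fisher diffusion started at $\mu_0$ is a process $\mu_t$ of probability vectors such that, for every function $g$,
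\begin{equation}\label{eq:wf}
d(\mu_tg)=\langle\sigma_tg,dW_t\rangle,\qquad(\sigma_tg)(x)=\sqrt{\mu_t(x)}\,\{g(x)-\mu_tg\},
\end{equation}
where $W$ is a Brownian motion in $\R^K$. A weak solution exists; see \citet[Chapters 5 and 10]{ethier1986}. Since $\langle\sigma_tg,\sigma_th\rangle=\operatorname{Cov}_{\mu_t}(g,h)$, It\^o's formula gives
\begin{equation}\label{eq:decay}
\E\operatorname{Cov}_{\mu_t}(g,h)=e^{-t}\operatorname{Cov}_{\mu_0}(g,h).
\end{equation}
Hence the bounded martingale $\mu_t$ converges to the point mass at a random point $X$, whose law is $\mu_0$.

The diffusion thus reveals one observation gradually. If all observations are revealed in parallel, the likelihood ratios become stochastic exponentials. The Gram matrix of their integrands is a sum of independent terms, and so it is close to its mean. Rotating the integrands onto vectors whose Gram matrix is exactly deterministic produces a Gaussian shift. The cost of this rotation is the quantity we must control.

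\subsection{Cross-fitted Localization}

The rotation is cheap when the prior is concentrated. An arbitrary prior need not be concentrated, but its posterior is. If $\cF$ is an independent experiment with posterior $\pi'$, conditioning on its outcome gives
\begin{equation}\label{eq:cond}
V_\pi(\cF\otimes\cE,u)=\E\,V_{\pi'}(\cE,u),
\end{equation}
where the expectation is under the prior predictive law of $\cF$. We use \eqref{eq:cond} twice. The posterior from the first half of the sample allows us to replace the second half by white noise. The posterior from that white noise then allows us to replace the first half.

\section{Gaussian Approximation under High-level Assumptions}\label{sec:high}

\begin{assumption}[Small Local Likelihood Ratios]\label{as:lr}
For some $\kappa\ge1$ and $\delta=\kappa/\sqrt n$, any two parameters with $d(\theta,\theta')^2\le300\log n$ index equivalent distributions, and
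\[
\|\log(p_\theta/p_{\theta'})\|_\infty\le\delta\max\{1,d(\theta,\theta')\}.
\]
\end{assumption}

Assumption \ref{as:lr} is a bounded form of the Lindeberg condition. Some restriction of this kind is needed even for two hypotheses: the uniform distributions on $[0,1]$ and $[0,1-1/n]$ have a non-Gaussian limit experiment. The assumption holds with fixed $\kappa$ whenever log-likelihood ratios are bounded by a constant times the Hellinger distance. It places no restriction on well separated pairs.

Let $\Theta$ be finite. We measure the spread of a prior by
\[
Q(\pi)=\sum_{\theta,\theta'}\sqrt{\pi_\theta\pi_{\theta'}}\,\exp\{d(\theta,\theta')^2/48\}\ \ge1.
\]
For a uniform prior on a set of bounded diameter, $Q(\pi)$ has the order of the cardinality of that set.

\begin{theorem}\label{thm:prior}
Let $\Theta$ be finite and let Assumption \ref{as:lr} hold. For every $\epsilon\in(0,1/2)$ there is $C_\epsilon$, depending only on $\epsilon$, such that for every prior $\pi$ and every $m\le n$,
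\[
\Delta_\pi(\cE_m,\cG_m)\le C_\epsilon\{\delta^2Q(\pi)\}^{1/2-\epsilon}.
\]
\end{theorem}

The square roots in $Q(\pi)$ are useful because posterior expectations of $\sqrt{\pi_\theta\pi_{\theta'}}$ are multiples of Hellinger affinities. The decay in \eqref{eq:aff} then outweighs the exponential factor in $Q$. This leads to the effective number of hypotheses
\[
\Lambda=\max_\theta\sum_{\theta'}\exp\{-d(\theta,\theta')^2/48\}\ \le|\Theta|.
\]

\begin{theorem}\label{thm:main}
Let $\Theta$ be finite and let Assumption \ref{as:lr} hold. For every $\epsilon\in(0,1/2)$,
\[
\Delta(\cE_n,\cG_n)\le2C_\epsilon\left(\frac{\kappa^2\Lambda}{n}\right)^{1/2-\epsilon}.
\]
\end{theorem}

\begin{remark}[Role of Chaining]
A pilot estimate of $\theta$ can be at distance of order $\sqrt{\log N}$ from the truth. Centering the coupling at that estimate would require $N\log N=o(n)$. The proof avoids this loss because a posterior cannot have many well separated points of appreciable weight. Long increments between likely parameters span a space of small dimension, and the many remaining increments are short.
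\end{remark}

\section{Sharp Thresholds under Primitive Conditions}\label{sec:prim}

\subsection{The Number of Hypotheses}

The following lower bound applies to all Gaussian shifts, so it cannot be avoided by changing the parametrization of the approximating model.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ with the following property. For all $n\ge1$, $N\ge2$ and $\kappa\ge1$, some family of at most $N$ distributions satisfies Assumption \ref{as:lr} and
\[
\inf_{\cF}\Delta(\cE_n,\cF)\ge c\min\{1,\kappa\sqrt{N/n}\},
\]
where $\cF$ ranges over all Gaussian shifts with the same parameter set.
\end{theorem}

The construction hides many skewed counts behind an orthogonal transformation. Each likelihood ratio averages over all counts, but the posterior as a whole retains their skewness. To first order, the posterior of a Gaussian shift of small diameter fluctuates symmetrically. A decision problem and its mirror image detect the difference.

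Theorems \ref{thm:main} and \ref{thm:lower} immediately give the threshold.

\begin{corollary}\label{cor:N}
Fix $\kappa\ge1$ and integers $N_n\ge2$. Then $\Delta(\cE_n,\cG_n)\to0$ uniformly over families of at most $N_n$ distributions satisfying Assumption \ref{as:lr} if and only if $N_n/n\to0$. The same condition is necessary and sufficient if $\cG_n$ may be replaced by an arbitrary Gaussian shift.
\end{corollary}

\subsection{The Metric Dimension}

We now allow $\Theta$ to be infinite.

\begin{assumption}[Metric Dimension]\label{as:dim}
For all $0<\eta\le r$, every $\eta$-separated subset of a $d$-ball of radius $r$ has at most $(C_0r/\eta)^D$ elements, where $C_0\ge1$ and $D\ge1$.
\end{assumption}

The condition is invariant under rescaling of $d$, so it is a property of the Hellinger metric. It holds for subsets of $D$-dimensional normed spaces, but it does not require the densities to lie near a linear space of small dimension.

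\begin{theorem}\label{thm:dim}
Fix $\kappa\ge3$ and $C_0\ge12$, and let $D_n\ge1$.
\begin{enumerate}
\item[(i)] If $\limsup_nD_n\log\log n/\log n<2$, then $\Delta(\cE_n,\cG_n)\to0$ for every sequence of families satisfying Assumptions \ref{as:lr} and \ref{as:dim} with $D=D_n$.
\item[(ii)] If $\liminf_nD_n\log\log n/\log n>2$, some sequence of finite families satisfies both assumptions for large $n$, and
\[
\liminf_n\Delta(\cE_n,\cG_n)\ge\Phi(1)-1/2>1/3.
\]
\end{enumerate}
\end{theorem}

The constant has a simple interpretation. In dimension $D$, the posterior can spread over a ball of radius about $\sqrt D$, which contains about $D^{D/2}$ separated hypotheses. The threshold is reached when this number equals $n$.

\begin{remark}[Scope of the Results]
We do not determine whether the $\epsilon$ in Theorem \ref{thm:main} can be removed, or what happens when $D_n\log\log n/\log n\to2$. The lower bound in Theorem \ref{thm:dim} concerns $\cG_n$, whereas Theorem \ref{thm:lower} covers every Gaussian shift. Models with unbounded local likelihood ratios are outside Assumption \ref{as:lr}.
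\end{remark}

\section{Conclusion}

Under a bounded Lindeberg condition, an i.i.d.\ experiment is close to Gaussian white noise as soon as its effective number of hypotheses is small relative to the sample size. This requirement is sharp, and so is the exponent $1/2$ in the error bound. In terms of metric dimension, the boundary is $2\log n/\log\log n$. Equivalence theorems for larger models must therefore use more than the dimension or cardinality of the parameter set.

\appendix

\section{Proofs of Main Results}\label{app:proofs}

\begin{proof}[Proof of Theorem \ref{thm:prior}]
Fix $\gamma\in(0,1/4]$ with $3\gamma/2\le\epsilon$. Write $Q=Q(\pi)$ and $\omega=\delta^2Q$. Since $\Delta_\pi\le1$ and $\omega\ge\delta^2$, we may assume that $\omega\le1$ and that $\delta$ is below a small absolute constant. In particular, $Q\le\delta^{-2}$.

\textit{Step 1: Localization.}
Let $\rho(\theta,\theta')=\max\{1,d(\theta,\theta')\}$ for $\theta\ne\theta'$, and $\rho(\theta,\theta)=0$. As $\rho^2\le d^2+1$, for all $r\ge0$,
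\begin{equation}\label{eq:pairs}
\sum_{\theta,\theta'}\sqrt{\pi_\theta\pi_{\theta'}}\,1\{\rho(\theta,\theta')>r\}\le2Qe^{-r^2/48}.
\end{equation}
Let $\theta_0$ maximize $\pi$, and put
\[
R^2=192\log(Q/\delta),\qquad S=\{\theta:\pi_\theta>0,\ d(\theta,\theta_0)\le R/2\}.
\]
Since $\pi_\theta\le\sqrt{\pi_\theta\pi_{\theta_0}}$, inequality \eqref{eq:pairs} gives $\pi(\Theta\setminus S)\le2\delta$. By \eqref{eq:restrict}, it suffices to treat $\pi1_S$. From now on, sums over $\theta$ run over $S$.

We have $1\le R^2\le576\log(1/\delta)\le288\log n$, so Assumption \ref{as:lr} applies to all pairs in $S$. Also $\delta R\le\log2$. Set $\mu_0=P_{\theta_0}$, $f_\theta=p_\theta/p_{\theta_0}$ and $y_\theta=f_\theta-1$. Then $1/2\le f_\theta\le2$. With the norm $\|g\|^2=m\,\mu_0g^2$,
\begin{equation}\label{eq:incr}
\|y_\theta-y_{\theta'}\|\le2\rho(\theta,\theta'),\qquad\|y_\theta-y_{\theta'}\|_\infty\le2\delta\rho(\theta,\theta').
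\end{equation}
In particular, $\|y_\theta\|\le2R$ and $\|y_\theta\|_\infty\le2\delta R$.

Let $\cG'$ be the Gaussian shift with means $y_\theta$ in the norm $\|\cdot\|$. After a common translation, the means of $\cG_m$ are $2(\sqrt{f_\theta}-1)=y_\theta-(\sqrt{f_\theta}-1)^2$. They differ from $y_\theta$ by at most $4\delta R^2$ in norm. By \eqref{eq:same}, replacing $\cG_m$ with $\cG'$ costs $O(\delta R^2)$.

Next replace each $f_\theta$ by its conditional expectation under $\mu_0$ given a finite partition. This preserves \eqref{eq:incr} and the range of $f_\theta$. Along a refining sequence of partitions, these functions converge in $L^2(\mu_0)$, so both experiments converge by \eqref{eq:same}. We may therefore assume that the sample space has finitely many points, say $K$, each with positive $\mu_0$-mass.

\textit{Step 2: Coupling of the likelihoods.}
Take $m$ independent solutions $\mu^i_t$ of \eqref{eq:wf}, with limits $X_i$. Let $\mathbb P$ be the underlying probability and $W$ the combined Brownian motion in $\R^{mK}$. Define
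\[
L_\theta(t)=\prod_{i=1}^m\mu^i_tf_\theta,\qquad\mathbb P_\theta=L_\theta(\infty)\,\mathbb P.
\]
As $L_\theta(\infty)=\prod_if_\theta(X_i)$, the experiment $(\mathbb P_\theta)$ is equivalent to $\cE_m$. Its density process satisfies
\[
dL_\theta=L_\theta\langle a_\theta,dW\rangle,\qquad a_\theta(t)=\big(\sigma^i_ty_\theta/\mu^i_tf_\theta\big)_{i\le m}.
\]
Under $\mathbb P_\theta$ the diffusions remain independent. The law of $\mu^i_t$ has density $\mu^i_tf_\theta$ relative to its law under $\mathbb P$. This density is at most $2$ and is within $2\delta R$ of $1$.

Let $\cV$ be the span of the $y_\theta$, with the inner product associated with $\|\cdot\|$. For fixed $t$, define $Z_t:\cV\to\R^{mK}$ and positive semidefinite operators $A_i$ on $\cV$ by
\[
Z_tg=e^{t/2}(\sigma^i_tg)_{i\le m},\qquad\langle g,A_ih\rangle=e^t\operatorname{Cov}_{\mu^i_t}(g,h).
\]
Then $Z_t^*Z_t=A:=\sum_iA_i$. By \eqref{eq:decay} and the density bound,
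\begin{equation}\label{eq:meanA}
\E A_i=I/m,\qquad\E_\theta A\preceq2I,\qquad\|\E_\theta A-I\|_{op}\le2\delta R.
\end{equation}

Let $O_t:\cV\to\R^{mK}$ be a linear isometry that minimizes
\[
\sum_\theta\pi_\theta L_\theta(t)\,|Z_ty_\theta-Oy_\theta|^2.
\]
The objective is continuous and the set of isometries is compact, so $O_t$ can be chosen as a Borel function of $(t,\mu^1_t,\dots,\mu^m_t)$. Put
\[
b_\theta(t)=e^{-t/2}O_ty_\theta,\qquad\zeta_\theta=\int_0^\infty\langle b_\theta,dW\rangle.
\]
The quadratic covariations of these integrals are deterministic. Hence $(\zeta_\theta)$ is centered Gaussian under $\mathbb P$, with covariance $\langle y_\theta,y_{\theta'}\rangle$. The measures $\widetilde{\mathbb P}_\theta=\exp(\zeta_\theta-\|y_\theta\|^2/2)\,\mathbb P$ therefore form an experiment equivalent to $\cG'$.

Girsanov's theorem gives
\[
\operatorname{KL}(\mathbb P_\theta\,\|\,\widetilde{\mathbb P}_\theta)=\tfrac12\,\E_\theta\int_0^\infty|a_\theta-b_\theta|^2\,dt,
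\]
and the integral has finite expectation by \eqref{eq:meanA}. Moreover,
\[
\E_\theta|a_\theta-e^{-t/2}Z_ty_\theta|^2\lesssim\delta^2R^2e^{-t}\,\E_\theta|Z_ty_\theta|^2\lesssim\delta^2R^4e^{-t}.
\]
Combining \eqref{eq:same}, Pinsker's inequality and Jensen's inequality with Step 1, we obtain
\begin{equation}\label{eq:reduce}
\Delta_\pi(\cE_m,\cG_m)^2\lesssim\delta^2R^4+\int_0^\infty e^{-t}\,\mathcal C(t)\,dt,
\end{equation}
where
\[
\mathcal C(t)=\E\min_O\sum_\theta\pi_\theta L_\theta(t)|Z_ty_\theta-Oy_\theta|^2.
\]

\textit{Step 3: Chaining.}
Put $x_j=2^j/Q$. By \eqref{eq:pairs} and Lemma \ref{lem:net}, there are sets $T_j\subset S$ with $|T_j|\le2^j$ such that $T_0=\{\theta_0\}$, $T_j=S$ for all large $j$, and
\[
r_j^2:=\sum_\theta\pi_\theta\rho(\theta,T_j)^2\lesssim
\begin{cases}1+\log(1/x_j),&x_j\le1,\\1/x_j,&x_j>1.\end{cases}
\]
Let $\theta[j]$ be a point of $T_j$ nearest to $\theta$ in $\rho$, and set $y^j_\theta=y_{\theta[j+1]}-y_{\theta[j]}$. Then $y_\theta=\sum_{j\ge0}y^j_\theta$, and the sum is finite.

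Take $w_j=C\max\{x_j,1/x_j\}^{\gamma/2}$, with $C$ depending only on $\gamma$ and large enough that $\sum_j1/w_j\le1$. Define deterministic operators on $\cV$ by
\[
B_j=w_j\sum_\theta\pi_\theta\,y^j_\theta(y^j_\theta)^*,\qquad B=\sum_jB_j.
\]
Then $\operatorname{rank}B_j\le3\cdot2^j$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:dom}
\sum_\theta\pi_\theta\,y_\theta y_\theta^*\preceq B.
\end{equation}
Let $\tau_j=x_j^{-\gamma}$ if $x_j\le1$, and $\tau_j=x_j^{-1+\gamma/2}$ otherwise. Summing geometric series shows that $\sum_{k\ge j}w_k(r_k^2+r_{k+1}^2)\lesssim\tau_j$. The two bounds in \eqref{eq:incr} therefore imply
\[
\sum_{k\ge j}\tr B_k\lesssim\tau_j,\qquad\sum_{k\ge j}\tr(B_kA_i)\lesssim e^t\delta^2\tau_j\quad\text{almost surely}.
\]
For $s>0$, Lemma \ref{lem:res} writes $B(B+s)^{-1}=\sum_jD_j(s)$ with $D_j(s)\succeq0$ and
\begin{equation}\label{eq:Dj}
\tr D_j(s)\lesssim\min\{2^j,\tau_j/s\},\qquad\tr\{D_j(s)A_i\}\lesssim e^t\delta^2\tau_j/s.
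\end{equation}
Since $\gamma\le1/4$, the following series decay geometrically on both sides of $x_j=1$:
\begin{equation}\label{eq:series}
\sum_j2^{j(1-\gamma)/2}\tau_j^{(1+\gamma)/2}\lesssim Q^{(1-\gamma)/2},\qquad\sum_j2^{j/3}\tau_j^{2/3}\lesssim Q^{1/3}.
\end{equation}

\textit{Step 4: Cost of the rotation.}
Fix $t$, and set $s_l=2^le^t\delta^2\omega^2$ for $l\ge0$. Let $\Pi_l$ be the spectral projection of $B$ onto eigenvalues above $s_l$, and let $\Gamma_l=\Pi_l-\Pi_{l+1}$. As $s_0\ge\delta^6$ and $\tr B\lesssim Q^\gamma$, only $O(\log(1/\delta))$ of the $\Gamma_l$ are nonzero. For a symmetric operator $M$, define the block triangular truncation
\[
\cT(M)=\sum_{l\ge0}\big(\Pi_{l+1}+\tfrac12\Gamma_l\big)M\,\Gamma_l.
\]
It is linear in $M$ and satisfies $\cT(M)+\cT(M)^*=\Pi_0M\Pi_0$.

Apply Lemma \ref{lem:proc} on the range of $\Pi_0$, with vectors $\Pi_0y_\theta$, weights $\pi_\theta L_\theta(t)$ and $X=\cT(A-I)$. Extend the resulting isometry to $\cV$. Taking expectations and using \eqref{eq:meanA},
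\[
\mathcal C(t)\lesssim\sum_\theta\pi_\theta\|(I-\Pi_0)y_\theta\|^2+\sum_\theta\pi_\theta\E_\theta\|\cT(A-I)y_\theta\|^2.
\]
The $A_i$ are independent under $\mathbb P_\theta$. Separating mean and variance, and using the density bound $2$, gives $\mathcal C(t)\lesssim\mathcal C_1+\mathcal C_2+\mathcal C_3$, where
\begin{align*}
\mathcal C_1&=\sum_\theta\pi_\theta\|(I-\Pi_0)y_\theta\|^2,\\
\mathcal C_2&=\sum_\theta\pi_\theta\|\cT(\E_\theta A-I)y_\theta\|^2,\\
\mathcal C_3&=\sum_i\E\sum_\theta\pi_\theta\|\cT(A_i)y_\theta\|^2.
\end{align*}

For the first term, \eqref{eq:dom}, \eqref{eq:Dj} and \eqref{eq:series} yield
\[
\mathcal C_1\le\tr\{(I-\Pi_0)B\}\le2s_0\sum_j\tr D_j(s_0)\lesssim s_0^{1/3}\sum_j2^{j/3}\tau_j^{2/3}\lesssim e^{t/3}\omega.
\]

For the second term, note that
\[
\|\cT(M)y\|\le\|M\|_{op}\sum_l\|\Gamma_ly\|\lesssim\sqrt{\log(1/\delta)}\,\|M\|_{op}\|y\|.
\]
By \eqref{eq:meanA}, it follows that $\mathcal C_2\lesssim\delta^2R^4\log(1/\delta)$.

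For the third term, $B\preceq2s_l$ on the range of $\Gamma_l$. Hence \eqref{eq:dom} gives
\[
\sum_\theta\pi_\theta\|\cT(A_i)y_\theta\|^2\le\sum_l2s_l\|\Pi_lA_i\Pi_l\|_{HS}^2\le\sum_l2s_l\{\tr(\Pi_lA_i)\}^2.
\]
We have $\Pi_l\preceq2B(B+s_l)^{-1}=2\sum_jD_j(s_l)$. Since $\sum_i\E A_i=I$, the bounds in \eqref{eq:Dj} imply
\[
\sum_i\E\big[\tr\{D_j(s)A_i\}\big]^2\lesssim\frac{e^t\delta^2\tau_j}{s}\,\tr D_j(s)\lesssim e^t\delta^2s^{-1-\gamma}\,2^{j(1-\gamma)}\tau_j^{1+\gamma}.
\]
Minkowski's inequality over $j$ and \eqref{eq:series} now give
\[
\mathcal C_3\lesssim e^t\delta^2Q^{1-\gamma}\sum_ls_l^{-\gamma}\lesssim e^{(1-\gamma)t}\omega^{1-3\gamma}.
\]

Substituting the three bounds into \eqref{eq:reduce},
\[
\Delta_\pi(\cE_m,\cG_m)^2\lesssim\delta^2\log^3(1/\delta)+\omega+\omega^{1-3\gamma}\lesssim\omega^{1-3\gamma},
\]
because $\delta^2\le\omega\le1$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
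We may take $C_\epsilon\ge1$, so the case $n=1$ is trivial. Otherwise write $n=m_1+m_2$ with $m_1,m_2\ge n/3$. Fix a prior $\pi$, and let $\pi'$ be its posterior in either $\cE_{m_1}$ or $\cG_{m_2}$.

Under the prior predictive law, $\E\sqrt{\pi'_\theta\pi'_{\theta'}}$ equals $\sqrt{\pi_\theta\pi_{\theta'}}$ times the affinity between the laws at $\theta$ and $\theta'$. By \eqref{eq:aff} and $2\sqrt{\pi_\theta\pi_{\theta'}}\le\pi_\theta+\pi_{\theta'}$,
\[
\E Q(\pi')\le\sum_{\theta,\theta'}\sqrt{\pi_\theta\pi_{\theta'}}\,e^{-d(\theta,\theta')^2/48}\le\Lambda.
\]
Identity \eqref{eq:cond}, Theorem \ref{thm:prior} and Jensen's inequality show that each of
\[
\Delta_\pi(\cE_{m_1}\otimes\cE_{m_2},\ \cE_{m_1}\otimes\cG_{m_2}),\qquad\Delta_\pi(\cE_{m_1}\otimes\cG_{m_2},\ \cG_{m_1}\otimes\cG_{m_2})
\]
is at most $C_\epsilon(\delta^2\Lambda)^{1/2-\epsilon}$. The product $\cG_{m_1}\otimes\cG_{m_2}$ is equivalent to $\cG_n$. The triangle inequality and \eqref{eq:rand} complete the proof.
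\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
\textit{Step 1: The family.}
Put $\lambda=1/10$ and $T=40$, and let $a_0\le1/20$ be a small absolute constant. Let $M$ be the largest power of two not exceeding $\min\{N/2,n\}$. Define
\[
\beta=\min\{\delta/3,\ a_0/\sqrt M\},\qquad a=\beta\sqrt M.
\]
Since $\delta\sqrt n\ge1$, the number $a$ is at least a constant multiple of $\min\{1,\delta\sqrt N\}$.

The sample space is $\{1,\dots,M\}\cup\{*\}$. Let $P_0$ give mass $\lambda/n$ to each $x\le M$ and the remaining mass to $*$. Let $\chi_0\equiv1,\chi_1,\dots,\chi_{M-1}$ be the Walsh functions on $\{1,\dots,M\}$. They take values $\pm1$, and $U=(\chi_j(x)/\sqrt M)_{j,x}$ is orthogonal. Extend them by $\chi_j(*)=0$, and set $h_j=\chi_j-P_0\chi_j$. Then $|h_j|\le1$ and $nP_0h_j^2\le\lambda M$.

For $\theta=(\sigma,j)\in\{\pm1\}\times\{0,\dots,M-1\}$, define
\[
dP_\theta/dP_0=1+\sigma\beta h_j.
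\]
All log-likelihood ratios are bounded by $3\beta\le\delta$, so Assumption \ref{as:lr} holds.

Let $z_x$ be the number of observations equal to $x$, minus $\lambda$, and put
\[
\xi_j=(Uz)_j=M^{-1/2}\sum_ih_j(X_i).
\]
Write $\E_0$ for expectation under $P_0^{\otimes n}$. Then $\E_0z_x^2\ge0.09$ and $\E_0\xi_j^4\le3\lambda^2+\lambda\le1$. The likelihood ratio $L_\theta$ of the sample satisfies
\begin{equation}\label{eq:lin}
\E_0(L_\theta-1-\sigma a\xi_j)^2\le e^{a^2}-1-a^2\le a^4.
\end{equation}

\textit{Step 2: An asymmetric functional.}
Equip $\R^M$ with the inner product $\langle y,y'\rangle=M^{-1}\sum_jy_jy'_j$, and let $v_-$ denote the coordinatewise negative part of $v$. Define
\[
k(u)=\tfrac14\|u\|^2+\tfrac14\|(U^\top u)_-\|^2,\qquad\Psi(y)=\sup_{u\in[-T,T]^M}\{\langle u,y\rangle-k(u)\}.
\]
Drop the constraint on $u$ and optimize over $U^\top u$ coordinatewise. Since $z_x\ge-\lambda$,
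\[
\Psi(-\xi)\le\tfrac12\|z\|^2+\tfrac12\|z_-\|^2\le\tfrac12\|z\|^2+\tfrac12\lambda^2.
\]
For a lower bound on $\Psi(\xi)$, let $u=2\xi-e$ be the coordinatewise truncation of $2\xi$ to $[-T,T]$. Then
\[
\langle u,\xi\rangle-\tfrac14\|u\|^2=\|z\|^2-\tfrac14\|e\|^2,\qquad\|(U^\top u)_-\|\le2\lambda+\|e\|.
\]
Thus $\Psi(\xi)\ge\|z\|^2-2\lambda^2-\|e\|^2$. Also $\E_0\|e\|^2\le16/T^2=0.01$. Consequently,
\begin{equation}\label{eq:gap}
\E_0\Psi(\xi)-\E_0\Psi(-\xi)\ge0.045-0.025-0.01=0.01.
\end{equation}

\textit{Step 3: Two decision problems.}
Use the uniform prior, actions $u\in[-T,T]^M$, and the two utilities
\[
g^\pm((\sigma,j),u)=\pm\sigma u_j-a\,k(u).
\]
Both are bounded by $2T$ in absolute value. Write $V_\pm$ for their Bayes values. By \eqref{eq:lin},
\[
|V_\pm(\cE_n)-a\,\E_0\Psi(\pm\xi)|\le2Ta^2.
\]
Together with \eqref{eq:gap}, this gives
\begin{equation}\label{eq:gapE}
V_+(\cE_n)-V_-(\cE_n)\ge a/100-4Ta^2.
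\end{equation}

Let $\cF$ be a Gaussian shift. If $\Delta(\cE_n,\cF)>a$, there is nothing to prove. Otherwise, each law of $\cE_n$ is within $a$ of $P_0^{\otimes n}$ in total variation, so any two laws of $\cF$ are within $4a$ of each other. Gaussian laws whose means are at distance $r$ have total variation distance $2\Phi(r/2)-1$. The means of $\cF$ therefore have diameter at most $12a$.

Take as reference measure the Gaussian law centered at the average of these means. The likelihood ratios are then $\exp(\zeta_\theta-\operatorname{Var}(\zeta_\theta)/2)$, where $\zeta$ is centered Gaussian and $\sum_\theta\zeta_\theta=0$. Each ratio is within $(12a)^2$ of $1+\zeta_\theta$ in $L^2$. Hence, up to an error of at most $288Ta^2$, the value $V_\pm(\cF)$ equals
\[
\E\sup_u\Big\{\pm\frac1{2M}\sum_{\sigma,j}\zeta_{(\sigma,j)}\sigma u_j-a\,k(u)\Big\}.
\]
This expression does not depend on the sign, because $\zeta$ and $-\zeta$ have the same law. Thus $|V_+(\cF)-V_-(\cF)|\le576Ta^2$.

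Each Bayes value differs between the experiments by at most $4T\Delta(\cE_n,\cF)$. By \eqref{eq:gapE},
\[
8T\,\Delta(\cE_n,\cF)\ge a/100-580Ta^2\ge a/200
\]
when $a_0$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
(i) Fix $\eta>0$, and take a maximal $\eta$-separated subset $\Theta_\eta$ of $\Theta$. It is finite by Assumption \ref{as:dim}, because $d$ is bounded. In both experiments, the laws at $\theta$ and $\theta'$ are within $d(\theta,\theta')/2$ in total variation. A kernel for $\Theta_\eta$ therefore works on all of $\Theta$ with an additional error of at most $\eta$.

Integrating the counting bound against $(r/24)e^{-r^2/48}\,dr$ gives, for $\Theta_\eta$,
\[
\Lambda\le1+(C_0/\eta)^D48^{D/2}\,\Gamma(D/2+1)\le1+\big(7C_0\sqrt D/\eta\big)^D.
\]
Under the condition in (i), $\limsup_n\log\Lambda/\log n<1$. Theorem \ref{thm:main} gives $\limsup_n\Delta(\cE_n,\cG_n)\le\eta$. Now let $\eta\to0$.

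(ii) Assumption \ref{as:dim} becomes weaker as $D$ increases. It therefore suffices to take $D=\lceil(2+b)\log n/\log\log n\rceil$ for a fixed small $b>0$. Put
\[
\ell=\lfloor\log_4(\log n/\log\log n)\rfloor,\qquad K=2^{D\ell}=n^{1+b/2+o(1)}.
\]
The parameter is $\theta=(\sigma,t)$, where $\sigma=\pm1$ and $t$ is one of the $K$ words of length $\ell$ over an alphabet of size $2^D$. Write $t|k$ for the prefix of length $k$. Assign distinct nonconstant Walsh functions $\chi_v$ on $\{1,\dots,M\}$ to all nonempty words $v$ of length at most $\ell$. This is possible with $M\le4K$. Define
\[
g_\theta=\sum_{k=1}^{\ell-1}2^{\ell-k}\chi_{t|k}+\sigma\chi_t,\qquad p_\theta=1+g_\theta/\sqrt n,
\]
where the densities are relative to the uniform distribution. Since $|g_\theta|\le2^\ell=o(\sqrt n)$, we have $d(\theta,\theta')=(1+o(1))\|g_\theta-g_{\theta'}\|_2$ uniformly.

We first check the assumptions. If $t$ and $t'$ first differ at position $k$, then
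\[
\sqrt2\,2^{\ell-k}\le\|g_\theta-g_{\theta'}\|_2\le2\cdot2^{\ell-k},\qquad\|g_\theta-g_{\theta'}\|_\infty\le4\cdot2^{\ell-k}.
\]
If only the signs differ, both norms equal $2$. Hence Assumption \ref{as:lr} holds with $\kappa=3$ for large $n$.

Consider an $\eta$-separated subset of a ball of radius $r$. Its points agree at all positions with $2^{\ell-k}>r$. They are distinguished by their signs and by their letters at positions with $\eta/3\le2^{\ell-k}\le r$. There are at most $1+\log_2(3r/\eta)$ such positions. The subset thus has at most $2(6r/\eta)^D\le(12r/\eta)^D$ elements, which verifies Assumption \ref{as:dim}.

Now use the uniform prior, actions $x\in\{1,\dots,M\}^n$, and the utility $\sigma s_t(x)$, where
\[
s_t(x)=\operatorname{sign}\sum_{i=1}^n\chi_t(x_i).
\]
In $\cE_n$, take the sample itself as the action. Since $P_\theta\chi_t=\sigma/\sqrt n$, the central limit theorem shows that the expected utility tends to $2\Phi(1)-1$.

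The experiment $\cG_n$ is within $O(4^\ell/\sqrt n)$ of the Gaussian shift with means $g_\theta$, by a Taylor expansion of the square root. In that shift, the coefficients $Y_v$ along the functions $\chi_v$ are sufficient. They are independent standard normal under the zero-mean reference law. The likelihood ratio at $(\sigma,t)$ is $F_te^{\sigma Y_t-1/2}$, where
\[
F_t=\exp\Big\{\sum_{k<\ell}\big(2^{\ell-k}Y_{t|k}-4^{\ell-k}/2\big)\Big\},\qquad\E F_t^2\le e^{4^\ell}=n^{o(1)}.
\]
The Bayes value is therefore
\[
\E\max_x\frac{e^{-1/2}}K\sum_tF_t\sinh(Y_t)\,s_t(x).
\]
Conditionally on all $F_t$ and $|Y_t|$, the signs of the $Y_t$ are independent and uniform. The maximal inequality for $M^n$ Rademacher sums, followed by Jensen's inequality, bounds this value by a constant times
\[
\Big(\frac{n\log M\cdot e^{4^\ell}}{K}\Big)^{1/2}=n^{-b/4+o(1)}.
\]
The utility has range $[-1,1]$, so $\liminf_n\Delta(\cE_n,\cG_n)\ge\Phi(1)-1/2$.
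\end{proof}

\section{Useful Lemmas and Auxiliary Results}\label{app:lemmas}

The first lemma is a matrix analogue of the bound of squared Hellinger distance by the $\chi^2$ divergence. Its left side is a squared Bures--Wasserstein distance, and the proof uses the usual optimal map for that distance; see \citet{bhatia2019}.

\begin{lemma}\label{lem:proc}
Let $\mathcal U$ be a Euclidean space of dimension at most $p$, and let $Z:\mathcal U\to\R^p$ be linear. Suppose $X$ is an operator on $\mathcal U$ with $X+X^*=Z^*Z-I$. For any finite collection of vectors $v_\theta\in\mathcal U$ and weights $w_\theta\ge0$,
\[
\min_O\sum_\theta w_\theta|Zv_\theta-Ov_\theta|^2\le4\sum_\theta w_\theta\|Xv_\theta\|^2,
\]
where the minimum is over linear isometries $O:\mathcal U\to\R^p$.
\end{lemma}

\begin{proof}
Put $A=Z^*Z$ and $G=\sum_\theta w_\theta v_\theta v_\theta^*$. We may assume that both are invertible. Indeed, we can perturb $Z$ and $G$, add half the change in $A$ to $X$, and pass to the limit by compactness of the set of isometries.

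Let $P=(GAG)^{1/2}$ and $Y=PG^{-1}-I$. Then $(I+Y)^*(I+Y)=A$, so $O=Z(I+Y)^{-1}$ is an isometry. Its cost is $q=\tr(YGY^*)$. The operator $YG=P-G$ is symmetric. Using $A-I=Y+Y^*+Y^*Y$,
\[
\tr\{(A-I)YG\}=2q+\tr\{Y(P-G)Y^*\}\ge q.
\]
The left side also equals $2\tr(XGY^*)$, which is at most $2\{\tr(XGX^*)\}^{1/2}q^{1/2}$. Hence $q\le4\tr(XGX^*)$.
\end{proof}

The second lemma obtains the chaining sets by sampling in proportion to $\sqrt\pi$.

\begin{lemma}\label{lem:net}
Let $(S,\rho)$ be a finite metric space with positive weights $\pi_\theta$ of total mass at most $1$, and suppose that \eqref{eq:pairs} holds. For every integer $k\ge1$ there is a set $T\subset S$ with $|T|\le k$ and
\[
\sum_\theta\pi_\theta\rho(\theta,T)^2\lesssim
\begin{cases}1+\log(Q/k),&k\le Q,\\Q/k,&k>Q.\end{cases}
\]
For $k=1$, any point of maximal weight may be used.
\end{lemma}

\begin{proof}
Let $z=\sum_\theta\sqrt{\pi_\theta}$ and $q_\theta=\sqrt{\pi_\theta}/z$. Form $T$ from $k$ independent draws from $q$. Write $\bar q_\theta(r)$ for the $q$-mass of $\{\theta':\rho(\theta,\theta')>r\}$. Then $\bar q_\theta(r)\le1-q_\theta$, and $q_\theta(1-q_\theta)^{k-1}\le1/k$. Therefore
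\[
\E\sum_\theta\pi_\theta1\{\rho(\theta,T)>r\}=z^2\sum_\theta q_\theta^2\,\bar q_\theta(r)^k\le\frac{z^2}k\sum_\theta q_\theta\,\bar q_\theta(r)\le\frac{2Q}ke^{-r^2/48}.
\]
The left side is also at most $1$. Integrate the smaller of the two bounds against $2r\,dr$, and choose a realization of $T$ no worse than the mean. For a point $\theta_0$ of maximal weight, the same tail bound with $k=1$ follows from $\pi_\theta\le\sqrt{\pi_\theta\pi_{\theta_0}}$.
\end{proof}

The last lemma separates the chaining levels without requiring their operators to commute.

\begin{lemma}\label{lem:res}
Let $B_0,\dots,B_J$ be positive semidefinite operators on a Euclidean space, with sum $B$, and let $s>0$. Then $B(B+s)^{-1}=\sum_jD_j$, where
\[
0\preceq D_j\preceq I,\qquad D_j\preceq s^{-1}\sum_{k\ge j}B_k,\qquad\operatorname{rank}D_j\le\operatorname{rank}B_j.
\]
\end{lemma}

\begin{proof}
Put $H_j=\sum_{k\ge j}B_k$ and $H_{J+1}=0$, and define
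\[
D_j=s(H_{j+1}+s)^{-1}-s(H_j+s)^{-1}.
\]
The sum telescopes to $B(B+s)^{-1}$. Inversion reverses the positive definite order, so $D_j\succeq0$. The identity $D_j=s(H_{j+1}+s)^{-1}B_j(H_j+s)^{-1}$ gives the rank bound. Finally, $D_j\preceq H_j(H_j+s)^{-1}$, and this operator is bounded above by both $I$ and $H_j/s$.
\end{proof}

\begin{thebibliography}{99}
\bibitem[Bhatia et al.(2019)]{bhatia2019} Bhatia, R., Jain, T. and Lim, Y. (2019). On the Bures--Wasserstein distance between positive definite matrices. \emph{Expositiones Mathematicae} 37, 165--191.
\bibitem[Brown et al.(2004)]{brown2004} Brown, L. D., Carter, A. V., Low, M. G. and Zhang, C.-H. (2004). Equivalence theory for density estimation, Poisson processes and Gaussian white noise with drift. \emph{Annals of Statistics} 32, 2074--2097.
\bibitem[Brown and Low(1996)]{brownlow1996} Brown, L. D. and Low, M. G. (1996). Asymptotic equivalence of nonparametric regression and white noise. \emph{Annals of Statistics} 24, 2384--2398.
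\bibitem[Brown and Zhang(1998)]{brownzhang1998} Brown, L. D. and Zhang, C.-H. (1998). Asymptotic nonequivalence of nonparametric experiments when the smoothness index is 1/2. \emph{Annals of Statistics} 26, 279--287.
\bibitem[Carter(2002)]{carter2002} Carter, A. V. (2002). Deficiency distance between multinomial and multivariate normal experiments. \emph{Annals of Statistics} 30, 708--730.
\bibitem[Eldan(2013)]{eldan2013} Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geometric and Functional Analysis} 23, 532--569.
\bibitem[Eldan et al.(2020)]{emz2020} Eldan, R., Mikulincer, D. and Zhai, A. (2020). The CLT in high dimensions: quantitative bounds via martingale embedding. \emph{Annals of Probability} 48, 2494--2524.
\bibitem[Ethier and Kurtz(1986)]{ethier1986} Ethier, S. N. and Kurtz, T. G. (1986). \emph{Markov Processes: Characterization and Convergence}. Wiley.
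\bibitem[Le Cam(1964)]{lecam1964} Le Cam, L. (1964). Sufficiency and approximate sufficiency. \emph{Annals of Mathematical Statistics} 35, 1419--1455.
\bibitem[Le Cam(1973)]{lecam1973} Le Cam, L. (1973). Convergence of estimates under dimensionality restrictions. \emph{Annals of Statistics} 1, 38--53.
\bibitem[Le Cam(1985)]{lecam1985} Le Cam, L. (1985). Sur l'approximation de familles de mesures par des familles gaussiennes. \emph{Annales de l'Institut Henri Poincar\'e, Probabilit\'es et Statistiques} 21, 225--287.
\bibitem[Le Cam(1986)]{lecam1986} Le Cam, L. (1986). \emph{Asymptotic Methods in Statistical Decision Theory}. Springer.
\bibitem[Mammen(1987)]{mammen1987} Mammen, E. (1987). Optimal local Gaussian approximation of an exponential family. \emph{Probability Theory and Related Fields} 76, 103--119.
\bibitem[M\"uller(1979)]{muller1979} M\"uller, D. W. (1979). Asymptotically multinomial experiments and the extension of a theorem of Wald. \emph{Zeitschrift f\"ur Wahrscheinlichkeitstheorie und verwandte Gebiete} 50, 179--204.
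\bibitem[Nussbaum(1996)]{nussbaum1996} Nussbaum, M. (1996). Asymptotic equivalence of density estimation and Gaussian white noise. \emph{Annals of Statistics} 24, 2399--2430.
\bibitem[Ray and Schmidt-Hieber(2018)]{ray2018} Ray, K. and Schmidt-Hieber, J. (2018). The Le Cam distance between density estimation, Poisson processes and Gaussian white noise. \emph{Mathematical Statistics and Learning} 1, 101--170.
\bibitem[Rei{\ss}(2008)]{reiss2008} Rei{\ss}, M. (2008). Asymptotic equivalence for nonparametric regression with multivariate and random design. \emph{Annals of Statistics} 36, 1957--1982.
\bibitem[Talagrand(2014)]{talagrand2014} Talagrand, M. (2014). \emph{Upper and Lower Bounds for Stochastic Processes}. Springer.
\bibitem[Torgersen(1991)]{torgersen1991} Torgersen, E. (1991). \emph{Comparison of Statistical Experiments}. Cambridge University Press.
\bibitem[Zhai(2018)]{zhai2018} Zhai, A. (2018). A high-dimensional CLT in $\mathcal W_2$ distance with near optimal convergence rate. \emph{Probability Theory and Related Fields} 170, 821--845.
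\end{thebibliography}

\end{document}
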